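\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Dmod}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\tB}{\widetilde{\mathcal B}}
\newcommand{\gen}{\mathbf e}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}
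\newcommand{\im}{\operatorname{Im}}

\title[Complex oscillatory integrals with positive density]{Exact decay of complex oscillatory integrals with positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a holomorphic function on a complex manifold of dimension $n$, and let $\rho$ be a fixed positive test density. We determine the leading term of $\int e^{\lambda f-\overline{\lambda f}}\rho$ as $\lambda\to\infty$, with no restriction on the critical locus. Its order is $|\lambda|^{-2\alpha}(\log|\lambda|)^{m-1}$, where $\alpha$ is the minimal exponent and $m$ is its multiplicity, and its coefficient is given by a positive measure. Thus critical points never cancel one another, and the decay exponent is $n-\delta$ for a rational number $0\leq\delta<n$. This solves the decay problem raised in \cite[\S9]{Atom}. The proof combines the microlocal Bernstein--Sato equation with the positivity of polarizations on the lowest Hodge piece, the method of Davis, L\H{o}rincz, and Yang. We deduce that the minimal exponent of a complete intersection gives the largest nontrivial pole of its Archimedean zeta function. We also show that a holomorphic map to $\C^r$, $r<n$, is a submersion as soon as it sends one positive density to a density of class $C^{n-r-1}$. Over the reals, the analogous statement fails even for a cubic form with a single critical point.
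\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Oscillatory integrals and minimal exponents}
Let $X$ be a complex manifold of pure dimension $n\geq1$, and let $f$ be a holomorphic function which is nonconstant on each connected component. A \emph{test density} is a compactly supported smooth $(n,n)$-form. For such a form $\rho$, put
\[
E_\lambda=e^{\lambda f-\overline{\lambda f}},\qquad
I_\rho(\lambda)=\int_XE_\lambda\,\rho\qquad(\lambda\in\C).
\]
Thus $I_\rho$ is the Fourier transform of $f_*\rho$, and $E_\lambda=\exp(i\re(f/\varepsilon))$ for $\lambda=i/(2\varepsilon)$.

We call $\rho$ \emph{positive} if $\rho\geq0$, $\rho\neq0$, and $\rho$ vanishes to infinite order at each of its zeros. We then write $\Omega=\{\rho>0\}$. For example, a nonzero test density which is strictly positive on the interior of its support is positive. Changing $\rho$ away from $\Crit(f)$ changes $I_\rho$ by a rapidly decreasing function. Hence, when $\Crit(f)$ is compact, the results on $I_\rho$ below apply to every test density which is strictly positive along $\Crit(f)$.

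A nondegenerate critical point contributes a term of order $|\lambda|^{-n}$, and the phase $z^N$ contributes one of order $|\lambda|^{-2/N}$. In the lectures \cite[\S9]{Atom}, the exponent is written as $n-\delta$ with $\delta\in[0,n]$, and the isolated case is taken as evidence for a general conjecture \cite[Conjecture 9.15]{Atom}. We consider the problem in the following precise form.

\begin{problem}\label{prob}
Suppose that $\rho$ is positive and that $\Omega$ contains a critical point of $f$. Is the decay exponent of $I_\rho$ always of the form $n-\delta$ with $0\leq\delta\leq n$, and does it depend only on $f$ and $\Omega$? In particular, must $f_*\rho$ fail to be smooth?
\end{problem}

The difficulty is that $\rho$ is fixed. Different parts of a critical fiber could cancel, and the leading coefficient could vanish on $\rho$. Both things happen for real phases. As observed in \cite{Atom}, the contributions of $x^2+y^2$ and $-x^2-y^2$ on two copies of $\R^2$ cancel. Example~\ref{ex:real} below needs only one critical point.

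For $x\in\Crit(f)$, let $b_x(s)$ be the local Bernstein--Sato polynomial of $f-f(x)$, and put $\widetilde b_x(s)=b_x(s)/(s+1)$. This polynomial is nonconstant \cite{BM96}, and its roots are negative rational numbers \cite{Kas76}. We denote its largest root by $-\alpha_x$ and the multiplicity of that root by $m_x$. The number $\alpha_x$ is the \emph{minimal exponent} at $x$. By \cite[Theorem 0.4]{Sai94},
\begin{equation}\label{eq:saito}
0<\alpha_x\leq n/2.
\end{equation}
The closest earlier result allows the test density to vary.

\begin{theorem}[Davis--L\H{o}rincz--Yang \cite{DLY}]\label{thm:DLY}
Let $x\in\Crit(f)$ and $f(x)=0$. On a small neighborhood of $x$, the largest pole of the distribution-valued function $|f|^{2s}/\Gamma(s+1)$ is $-\alpha_x$, and its order is $m_x$.
\end{theorem}

For isolated singularities, the location of this pole is due to Loeser \cite{Loe85}. The existence of asymptotic expansions for $f_*\rho$ and $I_\rho$ goes back to Igusa \cite{Igu78} and Barlet \cite{Bar82}.

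\subsection{The leading term}
Let $\rho$ be positive, with $\Omega\cap\Crit(f)\neq\varnothing$. Only finitely many polynomials $b_x$ occur on a compact set. We may therefore define
\begin{equation}\label{eq:invariants}
\begin{gathered}
\alpha=\min\{\alpha_x:x\in\Omega\cap\Crit(f)\},\qquad
m=\max\{m_x:x\in\Omega\cap\Crit(f),\ \alpha_x=\alpha\},\\
C=\{x\in\Omega\cap\Crit(f):(\alpha_x,m_x)=(\alpha,m)\}.
\end{gathered}
\end{equation}
The set $f(C)$ is finite. If $\Omega\cap\Crit(f)=\varnothing$, we put $\alpha=\infty$.

\begin{theorem}\label{thm:main}
Let $\rho$ be a positive test density. If $\alpha=\infty$, then $I_\rho$ is rapidly decreasing. Otherwise, uniformly in $\arg\lambda$,
\begin{equation}\label{eq:main}
I_\rho(\lambda)=\frac{(\log|\lambda|^2)^{m-1}}{|\lambda|^{2\alpha}}
\left(\sum_{c\in f(C)}A_c\,e^{\lambda c-\overline{\lambda c}}
+O\Bigl(\frac1{\log|\lambda|}\Bigr)\right),
\end{equation}
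and every $A_c$ is a strictly positive real number. More precisely, $A_c$ is the pairing of $\rho$ with a positive measure on $\Omega$. This measure depends only on $f$, $\Omega$, and $c$, and its support is $C\cap f^{-1}(c)$.
\end{theorem}

Here a \emph{positive measure} means a distribution which is nonnegative on nonnegative test densities. The critical locus may have any dimension, and the fibers of $f$ need not be reduced. The theorem answers Problem~\ref{prob} affirmatively.

\begin{corollary}\label{cor:decay}
Assume that $\alpha<\infty$, and put $\delta=n-2\alpha$. Then $\delta\in\mathbb Q\cap[0,n)$, and along every ray in $\C$,
\[
0<\limsup_{|\lambda|\to\infty}
\frac{|\lambda|^{n-\delta}\,|I_\rho(\lambda)|}{(\log|\lambda|)^{m-1}}<\infty.
\]
For an integer $k\geq0$, the measure $f_*\rho$ has a density of class $C^k$ if and only if $\alpha>1+k/2$.
\end{corollary}

\subsection{Tuples and Archimedean zeta functions}
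Let $F=(f_1,\ldots,f_r):X\to\C^r$ be holomorphic and nonconstant on each component. For a test density $\rho$, set
\[
\zeta_{F,\rho}(s)=\int_X\bigl(|f_1|^2+\cdots+|f_r|^2\bigr)^s\rho.
\]
By resolution of singularities, this function continues meromorphically, with poles in $\mathbb Q_{<0}$. A submersion can only produce simple poles at $-r,-r-1,\ldots$, so we divide by $\Gamma(s+r)$.

Consider the function
\[
g=y_1f_1+\cdots+y_rf_r\qquad\text{on }X\times(\C^r\setminus\{0\}).
\]
For positive $\rho$, let $\alpha_F$ and $m_F$ be the numbers \eqref{eq:invariants} for $g$ on $\Omega\times(\C^r\setminus\{0\})$. They are well defined because the local invariants of $g$ are unchanged by scaling $y$. One has $\alpha_F=\infty$ exactly when $F$ is a submersion along $\Omega\cap F^{-1}(0)$. If $F$ is algebraic and defines a complete intersection of codimension $r$, then $\alpha_F$ is its minimal exponent along $\Omega$, by a theorem of Chen, Dirks, Musta\c{t}\u{a}, and Olano \cite[Theorem 1.1]{CDMO}.

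\begin{theorem}\label{thm:tuples}
Let $\rho$ be a positive test density.
\begin{enumerate}
\item If $\alpha_F=\infty$, then $\zeta_{F,\rho}(s)/\Gamma(s+r)$ is entire. Otherwise its largest pole is $-\alpha_F$. This pole has order $m_F$ and a positive leading coefficient.
\item If $F_*\rho$ has a density of class $C^k$ near $0$, then $\alpha_F>r+k/2$.
\item If $F_*\rho$ has a density of class $C^k$ with $k=\max\{n-r-1,0\}$, then $F$ is a submersion on $\Omega$.
\end{enumerate}
\end{theorem}

Assertion~(1) extends Theorem~\ref{thm:DLY} to every codimension. The statement of Theorem~\ref{thm:DLY} for $g$ is not enough for this, because $\zeta_{F,\rho}$ corresponds to densities which are unitarily invariant in $y$. One has to exclude cancellation between the different directions $y$.

\subsection{Proof strategy}
The microlocal Bernstein--Sato equation is a differential equation for $E_\lambda$. Together with its complex conjugate, it leaves one possible leading term near a critical point $x$, and this term does not depend on $\arg\lambda$. Its coefficient is a distribution $\mu_x$.

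When $\alpha_x\notin\Z$, a Mellin transform expresses $\mu_x$ through the polarization of nearby cycles, evaluated on a section of the lowest Hodge piece. The use of this section and of the definiteness of the polarization on it is the method of \cite{DLY}; the definiteness also appears in the work of Davis and Vilonen \cite{DV}. We need the conclusion that $\mu_x$ is a measure whose sign does not depend on the singularity or on the dimension of its support. A monomial model then shows that this sign is always positive. Adding a square reduces integral exponents to the nonintegral case. Finally, the flatness of $\rho$ along its zeros removes all contributions from outside $\Omega$.

\subsection{Organization}
Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:leading} constructs $\mu_x$ and compares it with a Laurent coefficient of $|f|^{2s}$. Section~\ref{sec:positivity} proves Theorem~\ref{thm:main}. Section~\ref{sec:tuples} proves Theorem~\ref{thm:tuples} and Corollary~\ref{cor:decay}, and ends with examples.

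\section{Expansions, \texorpdfstring{$V$}{V}-filtrations, and polarizations}\label{sec:prelim}

Distributions are continuous functionals on test densities. All $\Dmod_X$-modules are analytic left modules. We write $dA$ for Lebesgue measure on a complex vector space.

\subsection{Asymptotic expansions}
For $a-b\in\Z$, the symbol $\lambda^{-a}\bar\lambda^{-b}$ denotes $|\lambda|^{-2b}\lambda^{b-a}$. The following is the Fourier transform of the expansion of fiber integrals.

\begin{theorem}[\cite{Igu78,Bar82,BaMa87}]\label{thm:expansion}
Let $U\Subset X$ be open, and let $\Sigma$ be the finite set $f(\overline U\cap\Crit(f))$. There are an integer $e\geq1$ and unique distributions $u^c_{a,b,j}$ on $U$ such that, for every test density $\rho$ on $U$,
\[
I_\rho(\lambda)\sim\sum_{c\in\Sigma}e^{\lambda c-\overline{\lambda c}}
\sum_{a,b,j}u^c_{a,b,j}(\rho)\,\lambda^{-a}\bar\lambda^{-b}(\log|\lambda|^2)^j
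\]
uniformly in $\arg\lambda$. Here $a,b\in\frac1e\Z_{>0}$, $a-b\in\Z$, and $0\leq j\leq n$. The distribution $u^c_{a,b,j}$ is supported on $\Crit(f)\cap f^{-1}(c)$. If $\Sigma=\{0\}$, the expansion may be differentiated term by term in $\lambda$ and $\bar\lambda$.
\end{theorem}

We will also use a standard approximation; see \cite[Theorem 2.3.3 and its proof]{Hor}. For a closed set $Y$, there are smooth functions $0\leq\theta_\nu\leq1$ which vanish near $Y$, tend to $1$ pointwise outside $Y$, and satisfy
\begin{equation}\label{eq:cutoff}
\theta_\nu\varphi\longrightarrow\varphi\quad\text{in }C^k
\end{equation}
whenever $\varphi\in C^k_c$ vanishes on $Y$ together with its derivatives of order at most $k$.

\subsection{The microlocal \texorpdfstring{$b$}{b}-function}
Fix $x\in\Crit(f)$, assume that $f(x)=0$, and work near $x$. Let
\[
\B=\mathcal O_X[\partial_t]\gen\ \subset\ \tB=\mathcal O_X[\partial_t,\partial_t^{-1}]\gen
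\]
be the direct image of $\mathcal O_X$ under the graph embedding and its partial microlocalization. Thus $t\gen=f\gen$ and $\xi\gen=-\xi(f)\partial_t\gen$ for a vector field $\xi$ on $X$. Put $s=-\partial_tt$.

The Kashiwara--Malgrange filtration $V^\bullet\B$ is indexed so that $s+\gamma$ is nilpotent on $\gr_V^\gamma$. Its microlocal version is determined by
\begin{equation}\label{eq:microV}
V^\gamma\tB=V^\gamma\B\oplus\bigoplus_{j<0}\mathcal O_X\partial_t^j\gen\quad(\gamma\leq1),
\qquad \partial_t^kV^\gamma\tB=V^{\gamma-k}\tB\quad(k\in\Z).
\end{equation}
Set $G^k=\partial_t^{-k}\Dmod_X[s,\partial_t^{-1}]\gen$.

\begin{theorem}[Saito; {\cite[Theorems 0.3 and 0.8, \S2]{Sai94}, \cite[\S1]{Sai16}}]\label{thm:micro}
The following hold on stalks at $x$.
\begin{enumerate}
\item The minimal polynomial of $s$ on $G^0/G^1$ is $\widetilde b_x$.
\item One has $\alpha_x=\max\{\gamma:\gen\in V^\gamma\tB\}$, and $V^\gamma\tB\subseteq G^1$ for $\gamma\gg0$.
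\item The reduced Bernstein--Sato polynomial of $f+z^2$ at $(x,0)\in X\times\C$ is $\widetilde b_x(s+\frac12)$.
\end{enumerate}
\end{theorem}

\subsection{The polarization of nearby cycles}\label{sec:polarization}
Fix $0<\beta<1$. Put $M=\gr_V^\beta\B$ and $N=s+\beta$. The filtration $F_k\B=\bigoplus_{j\leq k}\mathcal O_X\partial_t^j\gen$ induces a filtration on $M$ with $NF_kM\subseteq F_{k+1}M$. Let $W$ be the monodromy filtration of $N$, centered at $0$, and let
\[
P_\ell=\ker\bigl(N^{\ell+1}:\gr^W_\ell M\to\gr^W_{-\ell-2}M\bigr)\qquad(\ell\geq0).
\]
We embed $\B$ in $\mathcal O_X[f^{-1},s]f^s$ by
\begin{equation}\label{eq:malgrange}
\partial_t^p\gen\longmapsto q_p(s)f^{s-p},\qquad q_p(s)=\prod_{j=0}^{p-1}(j-s).
\end{equation}
For sections $v(s)f^s$ and $w(s)f^s$ of $V^\beta\B$, the formula
\begin{equation}\label{eq:pairing}
S([v],[w])=\Res_{s=-\beta}\ v(s)\,\overline{w(\bar s)}\,|f|^{2s}
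\end{equation}
defines a distribution-valued pairing on $M$. It satisfies $S(Qv,Q'w)=Q\overline{Q'}S(v,w)$ for $Q,Q'\in\Dmod_X$, and $S(Nv,w)=S(v,Nw)$. Hence $S(N^\ell\cdot,\cdot)$ induces a pairing $S_\ell$ on $\gr^W_\ell M$.

By Saito's theory \cite{Sai88}, in the formulation with distribution-valued pairings \cite{Sab05,SS}, the module $P_\ell$ underlies a pure Hodge module, polarized by $S_\ell$ up to a universal constant. This is also the input used in \cite{DLY}. We list the parts of this statement that we need.

\begin{theorem}[\cite{Sai88,SS}]\label{thm:hodge}
Let $\ell\geq0$, and let $p\geq0$ be an integer with $F_{p-1}M=0$.
\begin{enumerate}
\item For every $k$, the map $N^\ell:F_k\gr^W_\ell M\to F_{k+\ell}\gr^W_{-\ell}M$ is bijective.
\item Locally, $(P_\ell,F)$ is an $S_\ell$-orthogonal direct sum of filtered modules $P_{\ell,Z}$ with irreducible strict supports $Z$. In particular, $P_{\ell,Z}$ has no nonzero section supported on a nowhere dense analytic subset of $Z$.
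\item There is a sign $\epsilon(n,p,\ell)$, independent of $f$, $\beta$, and $Z$, with the following property. Outside a nowhere dense analytic subset of $Z$, the sheaf $F_pP_{\ell,Z}$ is a vector bundle on $Z$. For a section $v$ of this bundle, $\epsilon(n,p,\ell)S_\ell(v,v)$ is a smooth positive measure on $Z$ which vanishes exactly at the zeros of $v$.
\item Let $h$ be a holomorphic function whose zero set is nowhere dense in $Z$, and let $v$ be a section of $F_pP_{\ell,Z}$. Locally there is an equation
\[
b(\sigma)h^\sigma v=Q(\sigma)h^{\sigma+1}v\qquad\text{in }P_{\ell,Z}[h^{-1},\sigma]h^\sigma,
\]
where $Q\in\Dmod_X[\sigma]$ and $b$ is monic with negative rational roots.
\end{enumerate}
\end{theorem}

Assertion~(3) is the positivity of the Hodge metric on the generic variation of Hodge structure on $Z$. The sign does not involve $\dim Z$, because polarizations are compatible with closed embeddings. Assertion~(4) says that the lowest Hodge piece of a module with strict support lies in $V^{>0}$ along $h$; see \cite[\S3.2]{Sai88}.

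\section{The leading distribution}\label{sec:leading}

In this section $x\in\Crit(f)$, $f(x)=0$, and $(\alpha,m)=(\alpha_x,m_x)$. We work on a small neighborhood $U$ of $x$ with $\Sigma=\{0\}$, and omit the superscript $c$.

\subsection{The differential equation}

\begin{lemma}\label{lem:radial}
On $U$, one has $u_{a,b,j}=0$ unless $a\geq\alpha$ and $b\geq\alpha$. Moreover, $u_{\alpha,\alpha,j}=0$ for $j\geq m$.
\end{lemma}

\begin{proof}
Consider the map from $\tB$ to functions on $U\times\C^*$ given by
\[
h\,\partial_t^j\gen\longmapsto h\,(-\lambda)^jE_\lambda.
\]
It is $\Dmod_X$-linear, and it transforms $\partial_t$, $t$, and $s$ into $-\lambda$, $\partial_\lambda$, and $\lambda\partial_\lambda$. Theorem~\ref{thm:micro}(1) therefore gives
\begin{equation}\label{eq:ode}
\widetilde b_x(\lambda\partial_\lambda)E_\lambda
=\sum_{k=1}^{K}\lambda^{-k}Q_k(\lambda\partial_\lambda)E_\lambda,
\qquad Q_k\in\Dmod_X[s].
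\end{equation}
Write $u_{a,b}(L)=\sum_ju_{a,b,j}L^j$. Fix $b$, and let $a$ be the least index with $u_{a,b}\neq0$, if there is one. The right-hand side of \eqref{eq:ode} has no term of type $\lambda^{-a}\bar\lambda^{-b}$. Hence
\[
\widetilde b_x(-a+\partial_L)\,u_{a,b}(L)=0.
\]
It follows that $-a$ is a root of $\widetilde b_x$ and that $\deg_Lu_{a,b}$ is smaller than its multiplicity. This proves $a\geq\alpha$ and the last assertion.

Finally, $\overline{I_\rho(\lambda)}=I_{\bar\rho}(-\lambda)$. By uniqueness of the expansion, $u_{b,a,j}=\pm\overline{u_{a,b,j}}$. Thus $b\geq\alpha$ as well.
\end{proof}

We call $\mu_x=u_{\alpha,\alpha,m-1}$ the \emph{leading distribution} at $x$. For some $\eta>0$, the lemma gives
\begin{equation}\label{eq:local-expansion}
I_\rho(\lambda)=|\lambda|^{-2\alpha}\Bigl(\mu_x(\rho)(\log|\lambda|^2)^{m-1}
+\sum_{j<m-1}u_{\alpha,\alpha,j}(\rho)(\log|\lambda|^2)^j\Bigr)+O(|\lambda|^{-2\alpha-\eta}).
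\end{equation}

\begin{lemma}\label{lem:square}
The function $f+z^2$ has invariants $(\alpha+\frac12,m)$ at $(x,0)$. Its leading distribution is $\mu_x\boxtimes\frac\pi2\operatorname{ev}_0$, where $\operatorname{ev}_0(\phi\,dA)=\phi(0)$.
\end{lemma}

\begin{proof}
The first assertion is Theorem~\ref{thm:micro}(3). By stationary phase,
\[
\int_\C e^{2i\im(\lambda z^2)}\phi\,dA=\frac{\pi}{2|\lambda|}\phi(0)+O(|\lambda|^{-2}).
\]
Multiplying by \eqref{eq:local-expansion} proves the second assertion on product densities. Their span is dense.
\end{proof}

\subsection{The Mellin transform}\label{sec:mellin}
The next calculation will be used for tuples as well, so we allow any $F:X\to\C^r$ as in the introduction. Fix a smooth function $\chi$ on $\R$ which is strictly positive on $(1,2)$ and zero elsewhere. Define $\Psi$, $J$, and $\kappa$ by
\[
\begin{gathered}
\Psi(\|w\|^2)=\int_{\C^r}e^{2i\im(y\cdot w)}\chi(\|y\|^2)\,dA(y),\qquad
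J(\tau)=\int_X\Psi(\tau\|F\|^2)\,\rho,\\
\kappa(s)=\pi^r\int_1^2\chi(v)v^{r+s-1}\,dv.
\end{gathered}
\]
Here $y\cdot w=\sum y_iw_i$. The function $w\mapsto\Psi(\|w\|^2)$ is a Schwartz function. All its moments vanish, because $\chi$ vanishes near $0$. The function $\kappa$ is entire and strictly positive on $\R$.

\begin{lemma}\label{lem:mellin}
For every test density $\rho$, and for $\re s$ negative and close to $0$,
\begin{equation}\label{eq:mellin}
\int_0^\infty J(\tau)\tau^{-s-1}\,d\tau
=\Gamma(-s)\,\kappa(s)\,\frac{\zeta_{F,\rho}(s)}{\Gamma(s+r)}.
\end{equation}
\end{lemma}

\begin{proof}
For such $s$, the function $\|F\|^{2s}$ is locally integrable. By Fubini's theorem, the left-hand side equals $\zeta_{F,\rho}(s)\int_0^\infty\Psi(\tau)\tau^{-s-1}d\tau$. The average of $e^{2i\im(y\cdot w)}$ over the sphere $\|y\|^2=v$ is $\Gamma(r)B(v\|w\|^2)$, where
\[
B(\tau)=\sum_{k\geq0}\frac{(-\tau)^k}{k!\,\Gamma(r+k)}.
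\]
This is a normalized Bessel function, and Weber's integral gives
\[
\int_0^\infty B(\tau)\tau^{-s-1}\,d\tau=\frac{\Gamma(-s)}{\Gamma(r+s)}.
\]
The integral converges absolutely for $-\frac14<\re s<0$. Since the image of $dA$ under $y\mapsto\|y\|^2$ is $\pi^rv^{r-1}dv/\Gamma(r)$, the formula follows.
\end{proof}

A term $A\tau^{-\alpha}(\log\tau)^{j}$ in the expansion of $J$ at infinity contributes
\begin{equation}\label{eq:polar}
\frac{A\,j!}{(s+\alpha)^{j+1}}
\end{equation}
to the meromorphic continuation of the left-hand side of \eqref{eq:mellin}.

\begin{proposition}\label{prop:laurent}
Assume that $\alpha\notin\Z$. On $U$, the distribution $|f|^{2s}$ has a pole of order at most $m$ at $-\alpha$. If $R=\lim_{s\to-\alpha}(s+\alpha)^m|f|^{2s}$, then
\begin{equation}\label{eq:mu-R}
\mu_x=\frac{\Gamma(\alpha)}{(m-1)!\,\Gamma(1-\alpha)}\,R.
\end{equation}
\end{proposition}

\begin{proof}
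Take $r=1$ and $F=f$. Then $J(\tau)=\int_\C I_\rho(\sqrt\tau\,y)\chi(|y|^2)\,dA(y)$. By \eqref{eq:local-expansion}, up to an error $O(\tau^{-\alpha-\eta/2})$, this is $\tau^{-\alpha}$ times a polynomial in $\log\tau$ of degree at most $m-1$. The coefficient of $(\log\tau)^{m-1}$ is $\kappa(-\alpha)\mu_x(\rho)$. Now apply \eqref{eq:mellin} and \eqref{eq:polar}.
\end{proof}

\section{Positivity and the leading term}\label{sec:positivity}

We first locate the section of $M$ which computes $R$. We then pass from the generic positivity in Theorem~\ref{thm:hodge}(3) to positivity everywhere. The first two subsections follow the method of \cite{DLY}; we give the proofs in the form needed here.

\subsection{The lowest Hodge piece}
Keep the notation of Section~\ref{sec:leading}. Assume that $\alpha=p+\beta$ with $p\in\Z_{\geq0}$ and $0<\beta<1$, and let $M$ be as in Section~\ref{sec:polarization}.

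\begin{lemma}\label{lem:lowest}
Near $x$, one has $F_{p-1}M=0$, and $\partial_t^p\gen$ defines a section $v$ of $F_pM\cap W_{m-1}M$. Its class $\bar v$ in $\gr^W_{m-1}M$ belongs to $F_pP_{m-1}$ and has nonzero germ at $x$.
\end{lemma}

\begin{proof}
We work on stalks at $x$. By Theorem~\ref{thm:micro}(2) and \eqref{eq:microV}, we have $\partial_t^j\gen\in V^{\alpha-j}\tB$. Hence $\partial_t^j\gen\in V^1\B$ for $0\leq j<p$, and $\partial_t^p\gen\in V^\beta\B$. Thus $F_{p-1}M=0$ and $v\in F_pM$.

We claim that $m$ is the least integer $k$ with $N^kv=0$. The operator $\partial_t^p$ identifies $\gr_V^\alpha\tB$ with $M$, and it transforms $s+\alpha$ into $N$. So $N^kv=0$ is equivalent to $(s+\alpha)^k\gen\in V^{>\alpha}\tB$. This holds for $k=m$, because $\widetilde b_x(s)\gen\in G^1\subseteq V^{\alpha+1}\tB$ and the other factors of $\widetilde b_x$ act invertibly on $\gr_V^\alpha\tB$.

Conversely, suppose that $(s+\alpha)^k\gen\in V^{>\alpha}\tB$. A suitable product of factors $s+\gamma$ with $\gamma>\alpha$ carries this element into $V^{\gamma'}\tB$ with $\gamma'$ as large as we wish, and hence into $G^1$. Since $\gen$ generates $G^0/G^1$ over $\Dmod_X[s]$, Theorem~\ref{thm:micro}(1) gives $m\leq k$. This proves the claim.

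By Theorem~\ref{thm:hodge}(1), we have $F_k\gr^W_{-j}M=0$ whenever $j\geq0$ and $k<p+j$. As $W$ is finite, it follows that
\begin{equation}\label{eq:FW}
F_kM\cap W_{-j}M=0\qquad(j\geq0,\ k<p+j).
\end{equation}
Let $\ell$ be the least integer with $v\in W_\ell M$. Taking $j=1$ in \eqref{eq:FW} shows that $\ell\geq0$. Then $N^\ell v\neq0$, since $N^\ell$ is injective on $\gr^W_\ell M$. On the other hand,
\[
N^{\ell+1}v\in F_{p+\ell+1}M\cap W_{-\ell-2}M=0.
\]
Therefore $\ell=m-1$, and $\bar v$ is primitive.
\end{proof}

\subsection{Positivity across the singular locus}

\begin{lemma}[cf.\ \cite{DV,DLY}]\label{lem:measure}
Suppose that $F_{p-1}M=0$, and let $w$ be a section of $F_pP_\ell$ near $x$. Then $\epsilon(n,p,\ell)S_\ell(w,w)$ is a positive measure near $x$. If the germ of $w$ at $x$ is nonzero, then $x$ lies in its support.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:hodge}(2), we may assume that $w$ is a section of one summand $P_{\ell,Z}$. Put $T=\epsilon(n,p,\ell)S_\ell(w,w)$. Choose a holomorphic function $h$, with nowhere dense zero set in $Z$, which vanishes on the exceptional set in Theorem~\ref{thm:hodge}(3). After shrinking and rescaling, $|h|\leq1$ and $T$ has finite order. The restriction $T_0$ of $T$ to $\{h\neq0\}$ is a positive measure.

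For $\re\sigma\gg0$, the product $T_\sigma=|h|^{2\sigma}T$ is defined and holomorphic in $\sigma$. Fix a test density $\rho\geq0$. Apply \eqref{eq:cutoff} with $Y=\{h=0\}$, followed by Fatou's lemma and dominated convergence. This gives
\begin{equation}\label{eq:Tsigma}
T_\sigma(\rho)=\int_{\{h\neq0\}}|h|^{2\sigma}\rho\,dT_0\qquad(\re\sigma\gg0).
\end{equation}

Iterating the equation in Theorem~\ref{thm:hodge}(4), we obtain
\begin{equation}\label{eq:iterate}
b_k(\sigma)h^\sigma w=Q_k(\sigma)h^{\sigma+k}w,\qquad b_k(\sigma)=\prod_{j=0}^{k-1}b(\sigma+j).
\end{equation}
Choose $k$ so large that the product $|h|^{2\sigma+2k}T$ is defined and holomorphic for $\re\sigma>-1$. By sesquilinearity,
\[
b_k(\sigma)^2\,T_\sigma=Q_k(\sigma)\,\overline{Q_k(\bar\sigma)}\,T_{\sigma+k}
\]
on $\{h\neq0\}$. For $\re\sigma\gg0$, the same identity holds everywhere, again by \eqref{eq:cutoff}. The roots of $b_k$ are negative. Hence $T_\sigma$ continues holomorphically to $\re\sigma>-\eta$ for some $\eta>0$.

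Since $P_{\ell,Z}$ has no $h$-torsion, \eqref{eq:iterate} specializes to $Q_k(0)h^kw=b_k(0)w$ in $P_{\ell,Z}$. The value of the continuation at $\sigma=0$ is therefore
\[
b_k(0)^{-2}\,\epsilon(n,p,\ell)\,S_\ell\bigl(Q_k(0)h^kw,\,Q_k(0)h^kw\bigr)=T.
\]
The right-hand side of \eqref{eq:Tsigma} is the Laplace transform of a positive measure on $[0,\infty)$. By Landau's theorem \cite[Chapter II, Theorem 5b]{Wid}, its abscissa of convergence, if finite, is a singular point. So the integral converges at $\sigma=0$, and
\[
T(\rho)=\int_{\{h\neq0\}}\rho\,dT_0\geq0.
\]
If the germ of $w$ at $x$ is nonzero, then $w$ is nonzero at points of $Z\cap\{h\neq0\}$ arbitrarily close to $x$. Theorem~\ref{thm:hodge}(3) then gives $x\in\Supp T$.
\end{proof}

\subsection{Determination of the sign}

\begin{proposition}\label{prop:positive}
For every $x\in\Crit(f)$, the leading distribution $\mu_x$ of $f-f(x)$ is a positive measure near $x$, and $x\in\Supp\mu_x$.
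\end{proposition}

\begin{proof}
We may assume that $f(x)=0$. By Lemma~\ref{lem:square}, the assertions for $f$ and for $f+z^2$ are equivalent. We may thus assume that $\alpha=p+\beta\notin\Z$. Adding variables on which $f$ does not depend changes neither $(\alpha,m)$ nor the validity of the assertion. So we may also assume that $n\geq m+2p$.

Let $\bar v$ be as in Lemma~\ref{lem:lowest}. By \eqref{eq:malgrange}, \eqref{eq:pairing}, and Proposition~\ref{prop:laurent},
\[
S_{m-1}(\bar v,\bar v)
=\Res_{s=-\beta}\,(s+\beta)^{m-1}q_p(s)^2|f|^{2(s-p)}
=q_p(-\beta)^2R.
\]
Here $q_p(-\beta)\neq0$, and $\Gamma(1-\alpha)$ has sign $(-1)^p$. Formula~\eqref{eq:mu-R} and Lemma~\ref{lem:measure} show that
\begin{equation}\label{eq:signed}
(-1)^p\epsilon(n,p,m-1)\,\mu_x
\end{equation}
is a positive measure whose support contains $x$.

The sign in \eqref{eq:signed} depends only on $(n,p,m)$. We compute it on the function
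\[
f_0=(x_1\cdots x_m)^2+z_1^2+\cdots+z_{2p}^2
\]
at the origin of $\C^n$. The monomial $(x_1\cdots x_m)^2$ has reduced Bernstein--Sato polynomial $(s+\frac12)^m(s+1)^{m-1}$. On $\C^m$, its Laurent coefficient is $R=(\pi/2)^m\operatorname{ev}_0$. By \eqref{eq:mu-R}, its leading distribution is a nonzero positive measure. By Lemma~\ref{lem:square}, the function $f_0$ has invariants $(p+\frac12,m)$, and its leading distribution is again a nonzero positive measure. Applying \eqref{eq:signed} to $f_0$ gives $(-1)^p\epsilon(n,p,m-1)=1$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:expansion} on a neighborhood of $\Supp\rho$. The density $\rho$ is flat along the closed set $Y=X\setminus\Omega$. By \eqref{eq:cutoff}, every distribution $u$ on this neighborhood satisfies
\begin{equation}\label{eq:interior}
u(\rho)=\lim_{\nu}u(\theta_\nu\rho),
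\end{equation}
where each $\theta_\nu\rho$ has compact support in $\Omega$. In particular, $u(\rho)=0$ if $u|_\Omega=0$. This proves the assertion for $\alpha=\infty$.

Assume that $\alpha<\infty$, and let $x\in\Omega\cap\Crit(f)$ with $f(x)=c$. By Lemma~\ref{lem:radial}, the germ of $u^c_{a,b,j}$ at $x$ vanishes unless $a,b\geq\alpha_x\geq\alpha$. If this germ is nonzero and $a+b\leq2\alpha$, then
\[
a=b=\alpha_x=\alpha,\qquad j\leq m_x-1\leq m-1.
\]
Together with \eqref{eq:interior}, this gives an expansion of the form \eqref{eq:main}, with the sum taken over $\Sigma$ and $A_c=u^c_{\alpha,\alpha,m-1}(\rho)$.

Let $\mu^c$ be the restriction of $u^c_{\alpha,\alpha,m-1}$ to $\Omega$. The same inequalities show that $\mu^c$ vanishes outside $C\cap f^{-1}(c)$. Near a point $x$ of this set it equals $\mu_x$. By Proposition~\ref{prop:positive}, it is a positive measure with support $C\cap f^{-1}(c)$. From \eqref{eq:interior}, Fatou's lemma, and dominated convergence, we obtain
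\[
A_c=\int_\Omega\rho\,d\mu^c.
\]
Since $\rho>0$ on $\Omega$, this number is strictly positive for $c\in f(C)$ and zero otherwise.
\end{proof}

\section{Zeta functions of tuples and direct images}\label{sec:tuples}

\subsection{The largest nontrivial pole}
Let $F$, $g$, and $\rho$ be as in Theorem~\ref{thm:tuples}, and keep the notation of Section~\ref{sec:mellin}. The critical locus of $g$ is
\[
\Bigl\{(x,y):F(x)=0,\ \sum_iy_i\,df_i(x)=0\Bigr\},
\]
so $0$ is its only possible critical value. The density $\rho'=\rho\boxtimes\chi(\|y\|^2)dA(y)$ is positive. The set $\{\rho'>0\}$ meets every orbit of the scaling action on $\Omega\times(\C^r\setminus\{0\})$. Hence the invariants \eqref{eq:invariants} of $(g,\rho')$ are $\alpha_F$ and $m_F$.

By definition, $J(\tau)$ is the oscillatory integral of $(g,\rho')$ at $\lambda=\sqrt\tau$. By Theorem~\ref{thm:main}, it is rapidly decreasing if $\alpha_F=\infty$. Otherwise
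\begin{equation}\label{eq:J}
J(\tau)\sim A\,\tau^{-\alpha_F}(\log\tau)^{m_F-1},\qquad A>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tuples}(1)]
By Theorem~\ref{thm:expansion}, the function $J$ has a complete expansion at infinity, and it is bounded near $0$. The left-hand side of \eqref{eq:mellin} thus continues meromorphically to $\re s<0$, and it is holomorphic for $-\alpha_F<\re s<0$. If $\alpha_F<\infty$, then \eqref{eq:polar} and \eqref{eq:J} show that its leading polar term at $-\alpha_F$ is
\[
A\,(m_F-1)!\,(s+\alpha_F)^{-m_F}.
\]
All poles of $\zeta_{F,\rho}$ are real and negative. At such points, $\Gamma(-s)\kappa(s)$ is finite and strictly positive. The assertion follows from \eqref{eq:mellin}.
\end{proof}

\subsection{Regularity of direct images}

\begin{proof}[Proof of Theorem~\ref{thm:tuples}(2) and (3)]
Suppose that $F_*\rho=\phi\,dA$ near $0$, with $\phi$ of class $C^k$. Write $\phi$ as its Taylor polynomial of degree $k$ plus a remainder $o(\|w\|^k)$. We have
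\[
J(\tau)=\int_{\C^r}\Psi(\tau\|w\|^2)\,d(F_*\rho)(w).
\]
The kernel is a rescaled Schwartz function with vanishing moments. Hence the Taylor polynomial and the complement of a neighborhood of $0$ make rapidly decreasing contributions. The remainder contributes $o(\tau^{-r-k/2})$. Comparison with \eqref{eq:J} gives $\alpha_F>r+k/2$, which proves~(2).

For~(3), suppose that $F$ is not a submersion at some $x\in\Omega$. After a translation, $F(x)=0$. Then $g$ has a critical point $(x,y)$, and we may assume that $y_1\neq0$. Near this point,
\[
g=y_1\Bigl(f_1+\sum_{i\geq2}\frac{y_i}{y_1}f_i\Bigr)
\]
is a unit times a function of $n+r-1$ variables. Units do not change the Bernstein--Sato polynomial, so \eqref{eq:saito} gives $\alpha_F\leq(n+r-1)/2$. But~(2) with $k\geq n-r-1$ gives $\alpha_F>(n+r-1)/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decay}]
The bounds on $\delta$ follow from \eqref{eq:saito}. Fix a ray. By simultaneous Diophantine approximation, it contains arbitrarily large $\lambda$ for which all the factors $e^{\lambda c-\overline{\lambda c}}$ in \eqref{eq:main} are as close to $1$ as we wish. The upper limit in the corollary is therefore $2^{m-1}\sum_cA_c$.

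If $\alpha>1+k/2$, then $(1+|\lambda|)^kI_\rho(\lambda)$ is integrable on $\C$. By Fourier inversion, $f_*\rho$ has a density of class $C^k$. For the converse, apply Theorem~\ref{thm:tuples}(2) with $r=1$ and $F=f-c$, where $c\in f(C)$. In this case $g=y(f-c)$, so $\alpha_F=\alpha$.
\end{proof}

\subsection{Examples and sharpness}

\begin{example}[The order of differentiability]
Let $n\geq r+2$, and let
\[
F=(x_1,\ldots,x_{r-1},\ x_r^2+\cdots+x_n^2).
\]
Take for $\rho$ a product of positive densities in the separate variables, with $0\in\Omega$. The quadratic form has minimal exponent $(n-r+1)/2$. By Corollary~\ref{cor:decay}, $F_*\rho$ has a density of class $C^{n-r-2}$, although $F$ is not a submersion at $0$. Thus the value of $k$ in Theorem~\ref{thm:tuples}(3) is optimal.
\end{example}

\begin{example}[Zeros of finite order]
Let $\psi\geq0$ be a radial cutoff on $\C$ which equals $1$ near $0$. Let $k\geq0$ and $N\geq2$ be integers with $a=(k+1)/N\notin\Z$. The substitution $t=z^N$ gives
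\[
\int_\C e^{2i\im(\lambda z^N)}|z|^{2k}\psi\,dA
=\frac\pi N\,\frac{\Gamma(a)}{\Gamma(1-a)}\,|\lambda|^{-2a}+O(|\lambda|^{-\infty}).
\]
Put $\rho_0=\psi(x)\psi(y)\psi(z)\,dA$ on $\C^3$. Up to rapidly decreasing terms, the phase $x^2+y^2+z^2$ with density $\rho_0$ gives a positive multiple of $|\lambda|^{-3}$. The phase $x^6+y^6+z^6$ with density $|x|^{12}\rho_0$ gives a negative multiple of $|\lambda|^{-3}$, because $\Gamma(-\frac16)<0$. On the disjoint union of two copies of $\C^3$, a suitable positive combination of these densities therefore has a smooth direct image. So nonnegativity alone is not enough in Theorem~\ref{thm:main}.
\end{example}

\begin{example}[A real cubic]\label{ex:real}
On $\R\times\R^5$, consider
\[
f(x,y)=\tfrac13x^3-x\|y\|^2.
\]
Its only critical point is the origin. We claim that $f_*(\psi\,dx\,dy)$ is smooth for every test function $\psi$ which equals $1$ near the origin.

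Put $I(\lambda)=\int e^{i\lambda f}\psi\,dx\,dy$ for $\lambda>0$, and let $\xi$ be the Euler field. Integration by parts gives
\[
3\lambda I'(\lambda)+6I(\lambda)=-\int e^{i\lambda f}\xi(\psi)\,dx\,dy=O(\lambda^{-\infty}).
\]
Hence $I(\lambda)=c\lambda^{-2}+O(\lambda^{-\infty})$, with $c$ independent of $\psi$. For radial $\psi$, polar coordinates give
\[
\lambda^2I(\lambda)=\frac13\int_{S^5}\int_0^\infty e^{iuf(\theta)}\,u\,\psi\bigl((u/\lambda)^{1/3}\bigr)\,du\,d\theta.
\]
As a function of $t=f(\theta)$, the inner integral tends to $-(t+i0)^{-2}$. The convergence holds in distributions, and locally uniformly for $t\neq0$. Since $0$ is a regular value of $f|_{S^5}$, we get $c=-\frac13\int_{S^5}(f+i0)^{-2}d\theta$. The integrand is homogeneous of degree $-6$, so we may integrate over the cylinder $\|y\|=1$ instead. Thus $c$ is a multiple of
\[
\int_\R(P(x)+i0)^{-2}\,dx,\qquad P(x)=\tfrac13x^3-x.
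\]
This number is real, because $P$ is odd. The zeros of $P$ are simple, so it is the average of the integrals of $P^{-2}$ over the lines $\im x=\pm\varepsilon$. All zeros of $P$ are real, and hence both integrals vanish by Cauchy's theorem. Therefore $c=0$. Negative $\lambda$ is treated by complex conjugation, and the claim follows.
\end{example}

\end{document}
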